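\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\sech}{sech}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{prop}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}

\begin{document}

\title[Sampling for arbitrary totally positive generators]
{Sampling with derivatives and Gabor frames for arbitrary totally positive generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a separated set with bounded multiplicities and weighted lower Beurling density larger than one is a sampling set for the shift-invariant space of every totally positive function that is not of finite type. For finite type this is false, and we determine the missing condition. For sampling without derivatives we also settle the critical density: a separated set is sampling exactly when it contains a complete interpolating sequence, and this can be tested by ratios of finite determinants. As an application we characterize the semi-regular Gabor frames over separated sets for every continuous, integrable, totally positive window.
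\end{abstract}

\maketitle

\section{Introduction and results}

A function in a shift-invariant space has one free coefficient per unit length. One therefore hopes to recover it from any collection of values and derivatives that supplies, on average, more than one number per unit length. Gr\"ochenig, Romero and St\"ockler \cite{GRS20} proved this for two special kinds of totally positive generators. In this paper we decide the question for the whole class.

Throughout, a \emph{totally positive function} is a continuous, integrable, nonzero function $g$ such that $\det(g(x_i-y_k))_{i,k=1}^n\ge0$ whenever $x_1<\dots<x_n$ and $y_1<\dots<y_n$. Constant factors play no role, so we assume $\int g=1$. By Schoenberg's theorem \cite{Sch51}, in a strip around the imaginary axis we have $\cL g(s):=\int_\R g(x)e^{-sx}\,dx=1/E(s)$, where
\begin{equation}\label{eq:E}
E(s)=e^{-\alpha s^2+\beta s}\prod_{j=1}^{r}(1+\delta_js)e^{-\delta_js}.
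\end{equation}
Here $\alpha\ge0$, $\beta\in\R$, $\delta_j\in\R\setminus\{0\}$, $0\le r\le\infty$, and $0<\alpha+\sum\delta_j^2<\infty$. If $\alpha=0$ and $r<\infty$, then $g$ has \emph{finite type} $r$, and $r\geq2$ by continuity. In all other cases we say that $g$ has \emph{infinite type}. This includes the functions of \emph{Gaussian type} ($\alpha>0$, $r<\infty$), all powers $\sech^a x$ with $a>0$, the Gumbel density $e^{x-e^x}$, and many functions that are not analytic or that vanish on a half-line.

For $1\le p\le\infty$ let
\[
V^p(g)=\Big\{\sum_{k\in\Z}c_kg(\cdot-k):c\in\ell^p(\Z)\Big\}.
\]
Let $\Lambda\subseteq\R$ be separated and let $m:\Lambda\to\N$ be bounded. The pair $(\Lambda,m)$ is a \emph{sampling set} for $V^p(g)$ if
\begin{equation}\label{eq:samp}
\big\|\big(f^{(j)}(\lambda)\big)_{\lambda\in\Lambda,\ 0\le j<m(\lambda)}\big\|_{\ell^p}\asymp\|f\|_p,\qquad f\in V^p(g).
\end{equation}
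We write $n_\Lambda(J)=\sum_{\lambda\in\Lambda\cap J}m(\lambda)$ and
\[
D^-(\Lambda,m)=\liminf_{L\to\infty}\ \inf_{x\in\R}\frac{n_\Lambda([x,x+L])}{L}.
\]
If $m\equiv1$, we omit it from the notation. The main result is the following.

\begin{tm}\label{th:main}
Let $g$ be a totally positive function of infinite type, let $\Lambda\subseteq\R$ be separated, and let $m:\Lambda\to\N$ be bounded.

(i) If $D^-(\Lambda,m)>1$, then $(\Lambda,m)$ is a sampling set for $V^p(g)$ for all $1\le p\le\infty$.

(ii) If $(\Lambda,m)$ is a sampling set for some $V^p(g)$, then $D^-(\Lambda,m)\ge1$.
\end{tm}

Part (ii) is known \cite{GRS20}, and the new statement is (i). Its proof does not use the group structure of $\Z$, and we obtain it for translates of $g$ along an arbitrary separated set (Theorem~\ref{th:general}).

The hypothesis on $g$ cannot be weakened. A function of finite type can be translated so that $E(s)=\prod_{j=1}^r(1+\delta_js)$. It has $r-2$ continuous derivatives, and the density condition must be supplemented as follows.

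\begin{tm}\label{th:finite}
Let $g$ be of finite type $r\ge2$, normalized as above. Let $\Lambda$ be separated, $m\le r-1$, and $D^-(\Lambda,m)>1$. Then $(\Lambda,m)$ is a sampling set for $V^p(g)$ if and only if there is $\varepsilon>0$ such that
\begin{equation}\label{eq:SW}
n_\Lambda([k+\varepsilon,l-\varepsilon])\ge l-k-r+1\qquad\text{for all integers }k<l.
\end{equation}
\end{tm}

For instance, $\frac12\Z\setminus(0,r)$ has density $2$ and violates \eqref{eq:SW}. Thus the conclusion of Theorem~\ref{th:main}(i) holds for a totally positive function \emph{if and only if} it has infinite type.

These theorems leave out the sets of density exactly one. When no derivatives are sampled, we can treat these sets too. A sequence $(\lambda_i)_{i\in\Z}$ is \emph{complete interpolating} if $f\mapsto(f(\lambda_i))$ is an isomorphism from $V^2(g)$ onto $\ell^2(\Z)$. For a finite interval $I\subseteq\Z$ put
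\[
\Delta_\nu(I)=\det\big(g(\lambda_i-k-\nu)\big)_{i,k\in I},\qquad\nu=-1,0,1.
\]

\begin{tm}\label{th:critical}
Let $g$ be any totally positive function and let $\Lambda$ be separated. The following are equivalent.
\begin{itemize}
\item[(a)] $\Lambda$ is a sampling set for $V^2(g)$.
\item[(b)] $\Lambda$ contains a complete interpolating sequence.
\item[(c)] $\Lambda$ contains an increasing sequence $(\lambda_i)_{i\in\Z}$ with $\sup_i|\lambda_i-i|<\infty$ such that, for some $C>0$ and $0<q<1$,
\begin{equation}\label{eq:det}
\inf_{\#I=n}\Delta_0(I)>0\ \text{ for all }n,\qquad
\Delta_{\pm1}(I)\le Cq^{\#I}\Delta_0(I)\ \text{ for all }I.
\end{equation}
\end{itemize}
\end{tm}

In the two classical examples the determinants can be computed.

\begin{cor}\label{cor:gauss}
Let $g(x)=e^{-ax^2}$ or $g(x)=\sech(ax)$ with $a>0$. A separated set is a sampling set for $V^2(g)$ if and only if it contains an increasing sequence $(\lambda_i)_{i\in\Z}$ such that, for some $C>0$ and $\vartheta<1/2$,
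\[
\Big|\sum_{i\in I}(\lambda_i-i)\Big|\le C+\vartheta\,\#I\qquad\text{for all finite intervals }I\subseteq\Z.
\]
\end{cor}

Theorems~\ref{th:main} and~\ref{th:finite} also determine the semi-regular Gabor frames of all totally positive functions. In particular, for $g$ of infinite type and separated $\Lambda$, the time-frequency shifts of $g$ along $\Lambda\times b\Z$ form a frame if and only if $D^-(\Lambda)>b$. Section~\ref{sec:gabor} contains the multi-window version.

Theorem~\ref{th:main} was proved for functions of Gaussian type in \cite{GRS18} (without derivatives) and in \cite{GRS20}, where the hyperbolic secant is also treated. Density theorems without derivatives were later obtained for asymmetric hyperbolic secants by Baranov and Belov \cite{BB}, and for certain ratios of exponential polynomials, with nonuniform translates, by Ulanovskii and Zlotnikov \cite{UZ}. These works rely on the analytic continuation of the generator.

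For arbitrary totally positive functions, the strongest sampling result known to us is the recent Kadets-type theorem of de Dios Pont, Gr\"ochenig, Liehr, Shafkulovska and Taylor \cite{DGLST}, which builds on \cite{Gro23}. It says that $(\lambda_i)$ is complete interpolating if $\sup_i|\lambda_i-i-x_g|<1/2$ for a certain $x_g\in\R$, and it settles the frame set conjecture for rectangular lattices. It requires a sample near every point of $x_g+\Z$, so it does not apply to sets with a gap of length two or more, and it does not use derivatives. Krishtal and Wu \cite{KW} showed that suitably chosen complete interpolating sequences exist for every separated set of translates.

Theorem~\ref{th:finite} belongs to the Schoenberg--Whitney theory of splines \cite{SW} and is proved by its classical methods. Closely related sampling theorems appear in \cite{AG,GS13,GSh}. See also \cite{BS} on Gabor frames for the Poisson kernel, whose Fourier transform has type $2$. The averaging condition in Corollary~\ref{cor:gauss} is known to describe the complete interpolating sequences for these two generators \cite{BBG,BB}. The corollary adds that it accounts for all sampling sets.

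The proof of Theorem~\ref{th:main} has three steps.

(i) As in \cite{GRS18,GRS20}, Beurling's weak limits and Sj\"ostrand's version of Wiener's lemma reduce the problem to a uniqueness theorem for $V^\infty(g)$.

(ii) We prove a local rule of signs, which takes the place of Jensen's formula. It implies that a function $f=\sum c_kg(\cdot-k)$ with too many zeros is controlled at $x$ by the coefficients $c_k$ with $|k|>\theta|x|$ alone, for some $\theta>1$.

(iii) Conversely, $c_k$ is controlled by the values of $f$ near $k$. Iterating the two estimates forces extremely fast decay of $c$. The series $\sum c_ke^{-sk}$ is then an entire function which vanishes at the zeros of $E$, but grows too slowly to have that many real zeros.

We do not obtain explicit sampling constants, and we do not know the analogue of Theorem~\ref{th:critical} with multiplicities.

Section~2 collects estimates for totally positive functions and matrices, and Section~3 contains the reduction to uniqueness. The main arguments, which concern zero sets, are in Section~4. The sampling theorems are proved in Section~5 and applied to Gabor frames in Section~6. Two auxiliary proofs are deferred to Section~7.

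\section{Totally positive functions and matrices}

The letter $C$ denotes constants that may change from line to line.

\subsection{Estimates for the generator}
For small $\sigma>0$ and $|t|\le\sigma$, formula \eqref{eq:E} gives
\[
|E(t+i\xi)|\ge E(t)\,e^{\alpha\xi^2}\prod_j\big(1+\tfrac49\delta_j^2\xi^2\big)^{1/2}.
\]
By Laplace inversion on the lines $\operatorname{Re}s=\pm\sigma$, the derivative $g^{(j)}$ is continuous and
\begin{equation}\label{eq:decay}
|g^{(j)}(x)|\le C_je^{-\sigma|x|}.
\end{equation}
This holds for all $j$ if $g$ has infinite type, and for $j\le r-2$ if $g$ has finite type. If $\alpha>0$, then $g$ is real analytic.

We also need an upper bound for $E$. For $t\geq0$ set
\[
\kappa(t)=1+\sum_{j:\,2t|\delta_j|>1}|\delta_j|,\qquad\omega=\alpha+2\sum_j\delta_j^2.
\]
Then $\kappa$ is nondecreasing, and
\begin{equation}\label{eq:Ebound}
|E(t+i\xi)|\le\exp\big(\omega\xi^2+C|t|\kappa(|t|)\big),\qquad t,\xi\in\R.
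\end{equation}
Indeed, if $|\delta t|\le1/2$, the modulus of $(1+\delta s)e^{-\delta s}$ at $s=t+i\xi$ is at most
\[
(1+\delta t)e^{-\delta t}(1+4\delta^2\xi^2)^{1/2}\le e^{2\delta^2\xi^2}.
\]
In every case it is at most $(1+|\delta t|)e^{|\delta t|}(1+\delta^2\xi^2)^{1/2}\le e^{2|\delta t|+\delta^2\xi^2}$.

\subsection{Recovering the coefficients}
Let $\Gamma\subseteq\R$ be a separated set, say $|\gamma-\gamma'|\ge d>0$ for distinct $\gamma,\gamma'\in\Gamma$. We denote by $V^p(g,\Gamma)$ the space of all functions
\begin{equation}\label{eq:f}
f=\sum_{\gamma\in\Gamma}c_\gamma g(\cdot-\gamma),\qquad c\in\ell^p(\Gamma).
\end{equation}
An unweighted estimate for the coefficients is used in \cite{KW}. We need one with exponential weights and a good dependence on the exponent.

\begin{lemma}\label{lem:coef}
For $f\in V^\infty(g,\Gamma)$, $\gamma\in\Gamma$ and $t\in\R$,
\begin{equation}\label{eq:coef}
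|c_\gamma|e^{t\gamma}\le Ce^{C|t|\kappa(|t|)}\int_\R|f(x)|e^{tx}\,dx,
\end{equation}
where $C$ depends only on $g$ and $d$. Moreover, $\|f\|_p\asymp\|c\|_p$ for $1\le p\le\infty$.
\end{lemma}

\begin{proof}
By translation we may assume that the given point is $0\in\Gamma$. Let $T=2\pi/d$. By Ingham's inequality \cite{Ing}, the exponentials $e^{i\gamma\eta}$, $\gamma\in\Gamma$, form a Riesz sequence in $L^2(-T,T)$ with bounds depending only on $d$. Hence there is $h$ with $\|h\|_2\le C$ such that
\[
v(x)=e^{-x^2/(16\omega)}\int_{-T}^Th(\eta)e^{ix\eta}\,d\eta
\]
equals $1$ at $0$ and vanishes on $\Gamma\setminus\{0\}$. The entire function
\[
V(s)=\int_\R v(x)e^{sx}\,dx=4\sqrt{\pi\omega}\int_{-T}^Th(\eta)e^{4\omega(s+i\eta)^2}\,d\eta
\]
satisfies $|V(\tau+i\xi)|\le Ce^{4\omega\tau^2-2\omega\xi^2}$. By \eqref{eq:Ebound} and Cauchy's theorem,
\[
w(x)=\frac1{2\pi i}\int_{\operatorname{Re}s=\tau}E(s)V(s+t)e^{-sx}\,ds
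\]
is independent of $\tau\in\R$. The choices $\tau=\pm1$ give $|w(x)|\le C_te^{-|x|}$. The choice $\tau=0$ gives
\[
\int_\R w(x)g(x-y)\,dx=\frac1{2\pi}\int_\R V(t+i\xi)e^{-i\xi y}\,d\xi=e^{ty}v(y),
\]
and therefore $\int wf=c_0$. The choice $\tau=-t$ gives $|w(x)|\le Ce^{C|t|\kappa(|t|)}e^{tx}$, which proves \eqref{eq:coef}.

For $t=0$ we have also obtained $|c_\gamma|\le C\int|f(x)|e^{-|x-\gamma|}\,dx$, whence $\|c\|_p\le C\|f\|_p$. The reverse inequality follows from \eqref{eq:decay}.
\end{proof}

\subsection{Matrices}
A matrix is totally positive if all its minors are nonnegative, and strictly totally positive if they are all positive. We use three classical facts about a finite totally positive matrix $K$; see \cite{Pin}.
\begin{itemize}
\item[(T1)] $K$ is a limit of strictly totally positive matrices (Whitney's theorem).
\item[(T2)] If $K$ is square, then $\det K$ is at most the product of any diagonal entry and its complementary minor (Hadamard's inequality).
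\item[(T3)] If $K$ is invertible, then $(-1)^{i+k}(K^{-1})_{ik}\ge0$.
\end{itemize}

The next statement is needed only for Theorem~\ref{th:critical}. It is a version for non-Toeplitz matrices of Baxter's theorem on reflection coefficients \cite{Bax}, and it is proved in Section~\ref{sec:post}.

\begin{prop}\label{prop:baxter}
Let $A=(A_{ik})_{i,k\in\Z}$ be totally positive with $A_{ik}\le Ce^{-\sigma|i-k|}$. For finite intervals $I\subseteq\Z$ let $A_I=(A_{ik})_{i,k\in I}$ and $\Delta_\nu(I)=\det(A_{i,k+\nu})_{i,k\in I}$. Then \eqref{eq:det} holds if and only if all $A_I$ are invertible and $\sup_I\|A_I^{-1}\|_{\infty\to\infty}<\infty$. In this case $A$ is invertible on $\ell^2(\Z)$.
\end{prop}

\section{Sampling with multiplicities}

In this section $\Lambda$ and $\Gamma$ are separated and $m$ is bounded. If $g$ has finite type, we assume that $m\le r-1$. Sampling sets for $V^p(g,\Gamma)$ are defined as in \eqref{eq:samp}. We say that $f$ \emph{vanishes on} $(\Lambda,m)$ if $f^{(j)}(\lambda)=0$ for all $\lambda\in\Lambda$ and $j<m(\lambda)$.

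\subsection{Weak limits}
A triple $(\Lambda',m',\Gamma')$ is a \emph{weak limit} of $(\Lambda,m,\Gamma)$ if there are $\gamma_n\in\Gamma$ such that the counting measures of $\Lambda-\gamma_n$ (with multiplicities) and of $\Gamma-\gamma_n$ converge vaguely to those of $(\Lambda',m')$ and $\Gamma'$. By separation, every sequence $(\gamma_n)$ has a subsequence along which this happens. If $\Gamma=\Z$, then $\Gamma'=\Z$.

\begin{prop}\label{prop:weak}
The following are equivalent.
\begin{itemize}
\item[(a)] $(\Lambda,m)$ is a sampling set for $V^p(g,\Gamma)$ for some $p\in[1,\infty]$.
\item[(b)] The same holds for all $p\in[1,\infty]$.
\item[(c)] For every weak limit $(\Lambda',m',\Gamma')$, no nonzero $f\in V^\infty(g,\Gamma')$ vanishes on $(\Lambda',m')$.
\end{itemize}
\end{prop}

For $\Gamma=\Z$ this is \cite[Theorem 3.4]{GRS20}. The general case is proved in the same way; see Section~\ref{sec:post}.

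\subsection{Necessary density conditions}
We measure the excess of $(\Lambda,m)$ over $\Gamma$ by
\[
D^-(\Lambda,m;\Gamma)=\liminf_{L\to\infty}\ \inf_{x\in\R}\frac{n_\Lambda([x,x+L])-\#(\Gamma\cap[x,x+L])}{L}.
\]
Thus $D^-(\Lambda,m;\Z)=D^-(\Lambda,m)-1$. This quantity does not decrease under weak limits, since only boundedly many points can cross the endpoints of an interval in the limit.

\begin{prop}\label{prop:nec}
If $(\Lambda,m)$ is a sampling set for some $V^p(g,\Gamma)$, then $D^-(\Lambda,m;\Gamma)\ge0$.
\end{prop}

\begin{proof}
We may take $p=\infty$. Suppose that $n_\Lambda([a-R,b+R])<\#(\Gamma\cap[a,b])$. Then there is $c\ne0$, supported in $[a,b]$, such that all samples of $f$ in $[a-R,b+R]$ vanish. By \eqref{eq:decay}, the other samples are bounded by $Ce^{-\sigma R}\|c\|_\infty$. This is impossible once $R$ exceeds a constant independent of $a$ and $b$, and the claim follows.
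\end{proof}

\section{Density of zero sets}

\subsection{A local rule of signs}
A totally positive kernel does not increase the number of sign changes. For an infinite series this carries little information, since both numbers are usually infinite. We therefore prove a local statement, in the spirit of Laguerre's extension of Descartes' rule. We begin with matrices.

\begin{lemma}\label{lem:matrix}
Let $K$ be a finite totally positive matrix with rows $0,\dots,n$, where $n\ge1$. Split its columns into consecutive blocks $L<M<R$ with $\#M=n$. Let $c$ be real, and suppose that $y=Kc$ satisfies $y_{i-1}y_i<0$ for $i=1,\dots,n$. Then
\[
|y_0|\le\sum_{k\in L}|c_k|K_{0k}\qquad\text{or}\qquad|y_n|\le\sum_{k\in R}|c_k|K_{nk}.
\]
\end{lemma}

\begin{proof}
Suppose that both inequalities fail. All conditions on $y$ are then open, so by (T1) we may assume that $K$ is strictly totally positive. We may also assume that $(-1)^iy_i>0$.

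Let $b_i>0$ be the minor with columns $M$ and all rows except $i$, and let $F_k=\sum_i(-1)^ib_iK_{ik}$. This is the determinant formed by the column $k$ followed by the columns in $M$. Hence $F_k=0$ for $k\in M$. By (T2), we have $|F_k|\le b_0K_{0k}$ for $k\in L$ and $|F_k|\le b_nK_{nk}$ for $k\in R$. Consequently
\begin{align*}
b_0|y_0|+b_n|y_n|&\le\sum_{i=0}^nb_i|y_i|=\sum_kc_kF_k\\
&\le b_0\sum_{k\in L}|c_k|K_{0k}+b_n\sum_{k\in R}|c_k|K_{nk},
\end{align*}
which is a contradiction.
\end{proof}

To turn zeros of arbitrary multiplicity into sign changes, we perturb by distant translates of $g$.

\begin{lemma}\label{lem:hermite}
Let $g$ have infinite type, let $\rho>0$, and let $(Z,m)$ be a finite set with total multiplicity $N$. There is an $N$-dimensional space $H$, spanned by translates $g(\cdot-y)$ with $|y|>\rho$, in which Hermite interpolation on $(Z,m)$ is uniquely solvable.
\end{lemma}

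\begin{proof}
Otherwise the $N$ Hermite functionals are linearly dependent on the span of these translates. This means that a nontrivial real combination
\[
F(y)=\sum_{z\in Z}\sum_{j<m(z)}b_{z,j}\,g^{(j)}(z-y)
\]
vanishes for $|y|>\rho$. Near the imaginary axis,
\[
\int_\R F(y)e^{sy}\,dy=\frac{P(s)}{E(s)},\qquad P(s)=\sum_{z,j}b_{z,j}s^je^{sz}\not\equiv0.
\]
In particular $F\not\equiv0$. If $\alpha>0$, this contradicts the analyticity of $F$. If $\alpha=0$, then $E$ has infinitely many real zeros. Since the integral is entire, so does $P$. But a nonzero exponential polynomial with real exponents has only finitely many real zeros.
\end{proof}

\begin{prop}\label{prop:rule}
Let $g$ have infinite type and let $f\in V^\infty(g,\Gamma)$ have real coefficients. Suppose that $x'<x''$, $a<b$, and
\begin{equation}\label{eq:ends}
|f(x')|>\sum_{\gamma<a}|c_\gamma|g(x'-\gamma),\qquad
|f(x'')|>\sum_{\gamma>b}|c_\gamma|g(x''-\gamma).
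\end{equation}
Then $f$ has at most $\#(\Gamma\cap[a,b])$ zeros in $[x',x'']$, counted with multiplicities.
\end{prop}

\begin{proof}
Note that $f(x')f(x'')\neq0$. Suppose that $f$ vanishes on a finite set $(Z,m)$ in $(x',x'')$ with total multiplicity $N>\#(\Gamma\cap[a,b])$. Take $H$ from Lemma~\ref{lem:hermite} with $\rho=|a|+|b|$.

For small $\eta>0$, replace each $z\in Z$ by the points $z+j\eta$, $0\le j<m(z)$. This gives points $p_1<\dots<p_N$ in $(x',x'')$. Since divided differences converge to derivatives, interpolation at these points is uniquely solvable in $H$ for small $\eta$. For the same reason the interpolant of $f$ tends to its Hermite interpolant, which is zero, as $\eta\to0$. We subtract this interpolant from $f$ and then prescribe small values at the $p_i$. In this way we find an arbitrarily small $h\in H$ such that $f+h$ alternates strictly in sign on $x',p_1,\dots,p_N$.

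According to the sign at $x''$, we either append $x''$ to this list or put it in place of $p_N$. We obtain strict alternation at points $x'=x_0<\dots<x_n=x''$ with $n\ge N$.

If $h$ is small, then \eqref{eq:ends} remains valid for $f+h$, with the terms of $h$ included in the sums. None of these terms has its center in $[a,b]$. The alternation and \eqref{eq:ends} also persist for a sufficiently long finite partial sum. Finally, we insert centers with coefficient zero until $[a,b]$ contains exactly $n$ centers. The matrix $(g(x_i-y))$, where $y$ runs through all centers in increasing order, now contradicts Lemma~\ref{lem:matrix}.
\end{proof}

\subsection{Generators of infinite type}
The following uniqueness theorem is the core of the paper. It requires neither separation of the zeros nor a uniform density.

\begin{tm}\label{th:zeros}
Let $g$ have infinite type and let $\Gamma$ be separated. Let $\Lambda$ be locally finite and $m:\Lambda\to\N$. Suppose that, for some $\varepsilon>0$ and all large $x$,
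\begin{equation}\label{eq:excess}
n_\Lambda(J)\ge\#(\Gamma\cap J)+\varepsilon x\qquad\text{for }J=[0,x]\text{ and }J=[-x,0].
\end{equation}
If $f\in V^\infty(g,\Gamma)$ vanishes on $(\Lambda,m)$, then $f\equiv0$.
\end{tm}

\begin{proof}
Suppose that $f\not\equiv0$. Taking real or imaginary parts, we may assume that the coefficients in \eqref{eq:f} are real. Up to the value of $\varepsilon$, the hypothesis is invariant under a joint translation of $\Lambda$ and $\Gamma$, so we may assume that $f(0)\ne0$. The constants below may depend on $f$, but not on $t$ or $x$.

\smallskip
\emph{Step 1. The function is controlled by distant coefficients.}
Choose $a>0$ with $\sum_{|\gamma|>a}|c_\gamma|g(-\gamma)<|f(0)|$, and choose $\theta>1$ with $(\theta-1)/d<\varepsilon$. By \eqref{eq:excess}, for all large $x$,
\[
n_\Lambda([0,x])>\#(\Gamma\cap[-a,\theta x]).
\]
Consider Proposition~\ref{prop:rule} for the points $0<x$ and the interval $[-a,\theta x]$. Its conclusion fails and the first inequality in \eqref{eq:ends} holds. Therefore the second inequality fails. We argue symmetrically with the points $-x<0$ and the interval $[-\theta x,a]$. Thus there is $R$ such that
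\begin{equation}\label{eq:key}
|f(x)|\le\sum_{|\gamma|>\theta|x|}|c_\gamma|\,g(x-\gamma),\qquad|x|\ge R.
\end{equation}

\smallskip
\emph{Step 2. The coefficients decay very fast.}
For $t\ge0$ let
\[
M(t)=\sup_{\gamma\in\Gamma}|c_\gamma|e^{t|\gamma|}.
\]
This function is nondecreasing, and $0<M(0)<\infty$. Put $\mu=\sigma(\theta-1)/2$. By \eqref{eq:key} and \eqref{eq:decay},
\[
|f(x)|\le CM(t)e^{-(\theta t+2\mu)|x|},\qquad|x|\ge R.
\]
Since $|f|\le CM(0)$ on $[-R,R]$, it follows that
\begin{equation}\label{eq:one}
\int_\R|f(x)|e^{(\theta t+\mu)|x|}\,dx\le Ce^{Ct}M(t).
\end{equation}
On the other hand, \eqref{eq:coef} with exponent $t$ or $-t$, according to the sign of $\gamma$, gives
\begin{equation}\label{eq:two}
M(t)\le Ce^{Ct\kappa(t)}\int_\R|f(x)|e^{t|x|}\,dx.
\end{equation}
Hence $M(t)<\infty$ implies $M(\theta t+\mu)<\infty$, and so $M$ is finite everywhere. Combining \eqref{eq:two} with \eqref{eq:one} at $t/\theta$, we get
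\[
\log M(t)\le Ct\kappa(t)+\log M(t/\theta),\qquad t\ge1.
\]
We iterate until the argument drops below $1$. Since $\kappa$ is nondecreasing and $\sum_j\theta^{-j}<\infty$, the result is
\begin{equation}\label{eq:growth}
\log M(t)\le Ct\kappa(t),\qquad t\ge1.
\end{equation}

If $r<\infty$, then $\kappa$ is bounded, and \eqref{eq:growth} shows that $c$ has finite support. By \eqref{eq:key}, $f$ has compact support. But $\alpha>0$ in this case, so $f$ is real analytic, and we have a contradiction. From now on let $r=\infty$.

\smallskip
\emph{Step 3. Real zeros of a Dirichlet series.}
We translate once more, so that $0\in\Gamma$ and $c_0\ne0$. This preserves \eqref{eq:growth}. By Step 2, both $\cL f$ and
\[
P(s)=\sum_{\gamma\in\Gamma}c_\gamma e^{-s\gamma}
\]
are entire. The identity $P=E\cdot\cL f$ holds near the imaginary axis, hence everywhere. Counting multiplicities, $P$ therefore has at least
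\[
N(t)=\#\{j:t|\delta_j|\ge1\}
\]
zeros in $[-t,t]$. Note that $N(t)\to\infty$ and $N(t)\le t^2\sum_j\delta_j^2$.

Let $t\ge1+3/d$ be so large that $N(t)\ge1$. Put $n=\lfloor(N(t)-1)/2\rfloor$ and
\[
Q(x)=\prod_{\gamma\in\Gamma,\ 0<|\gamma|\le nd}\Big(1-\frac x\gamma\Big).
\]
The degree of $Q$ is at most $2n<N(t)$. By Rolle's theorem, each operator $1+\gamma^{-1}\frac{d}{ds}$ lowers the number of zeros in $[-t,t]$ by at most one. Hence $Q(-\frac{d}{ds})P$ has a zero $s\in[-t,t]$. In other words,
\[
c_0=-\sum_{|\gamma|>nd}c_\gamma Q(\gamma)e^{-s\gamma}.
\]
For $|\gamma|>nd$ let $l=\lceil|\gamma|/d\rceil\ge n$. By the separation of $\Gamma$,
\[
|Q(\gamma)|\le\prod_{j=1}^n\Big(1+\frac lj\Big)^2=\binom{l+n}{n}^2\le16^{\,l}\le16\,e^{3|\gamma|/d}\le16\,e^{(t-1)|\gamma|}.
\]
It follows that
\[
|c_0|\le16\sum_{|\gamma|>nd}|c_\gamma|e^{(2t-1)|\gamma|}\le16\,M(3t)\,e^{-tnd}\sum_{\gamma\in\Gamma}e^{-|\gamma|}.
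\]
Together with \eqref{eq:growth}, this yields $N(t)\le C\kappa(3t)$ for all large $t$.

The sum defining $\kappa(3t)$ has at most $N(6t)$ terms, and $\delta_j\to0$. Thus $\kappa(3t)=o(N(6t))$ as $t\to\infty$. In particular $N(6t)\ge100\,N(t)$ for all large $t$. Fixing such a $t$, we obtain $100^k\le N(6^kt)\le C\,36^k$ for every $k\in\N$. This contradiction completes the proof.
\end{proof}

\subsection{Generators of finite type}
Now let $E(s)=\prod_{j=1}^r(1+\delta_js)$. Every $f\in V^\infty(g)$ lies in $C^{r-2}(\R)$ and satisfies $E(\frac d{dx})f=0$ on $\R\setminus\Z$. We call the intervals $[i,i+1]$, $i\in\Z$, \emph{cells}. The next lemma is the usual zero count for splines.

\begin{lemma}\label{lem:spline}
Let $k<l$ be integers. Suppose that $f\in V^\infty(g)$ is real-valued and does not vanish identically on any cell in $[k,l]$. Then $f$ has at most $l-k+r-2$ zeros in $[k,l]$, where multiplicities are counted up to $r-1$.
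\end{lemma}

\begin{proof}
Call a list $z_1<\dots<z_n$ of zeros of $u\in C^j(\R)$, with multiplicities at most $j+1$, \emph{proper} if $u$ does not vanish identically on any $[z_i,z_{i+1}]$. Suppose that $j\geq1$, and let $\xi_i$ be a point where $|e^{x/\delta}u(x)|$ attains its maximum over $[z_i,z_{i+1}]$. Then $u+\delta u'$ vanishes at $\xi_i$, but does not vanish identically on $[z_i,\xi_i]$ or on $[\xi_i,z_{i+1}]$. So the $\xi_i$, together with the $z_i$ with multiplicities lowered by one, form a proper list for $u+\delta u'$. The total multiplicity has dropped by one.

The zeros of $f$ in $[k,l]$ form a proper list. After $r-2$ steps we have a proper list for a continuous function which solves $(1+\delta_1\frac d{dx})(1+\delta_2\frac d{dx})u=0$ inside each cell. A nontrivial solution has at most one real zero. Hence each cell contains at most one point of this list, and the bound follows.
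\end{proof}

\section{Proof of the sampling theorems}

\subsection{Infinite type}
Theorem~\ref{th:main} is the case $\Gamma=\Z$ of the following result.

\begin{tm}\label{th:general}
Let $g$ have infinite type, let $\Lambda$ and $\Gamma$ be separated, and let $m$ be bounded. If $D^-(\Lambda,m;\Gamma)>0$, then $(\Lambda,m)$ is a sampling set for $V^p(g,\Gamma)$ for all $1\le p\le\infty$. If it is a sampling set for some $p$, then $D^-(\Lambda,m;\Gamma)\ge0$.
\end{tm}

\begin{proof}
If $D^-(\Lambda,m;\Gamma)>0$, then every weak limit satisfies \eqref{eq:excess}. By Theorem~\ref{th:zeros}, condition (c) of Proposition~\ref{prop:weak} holds. The second assertion is Proposition~\ref{prop:nec}.
\end{proof}

Exchanging centers and samples gives the corresponding interpolation theorem.

\begin{cor}
Let $g$ have infinite type, and let $\Lambda$ be separated with upper Beurling density less than $1$. Then $f\mapsto f|_\Lambda$ maps $V^2(g)$ onto $\ell^2(\Lambda)$.
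\end{cor}

\begin{proof}
By Theorem~\ref{th:general}, $\Z$ is a sampling set for $V^2(g(-\,\cdot),\Lambda)$. Thus the transpose of the matrix $(g(\lambda-k))_{\lambda\in\Lambda,k\in\Z}$ is bounded below, and the matrix itself is onto.
\end{proof}

\subsection{Finite type}
\begin{proof}[Proof of Theorem~\ref{th:finite}]
Assume \eqref{eq:SW}. Every weak limit $(\Lambda',m')$ also satisfies \eqref{eq:SW} and has lower density larger than $1$. Suppose that a nonzero real-valued $f\in V^\infty(g)$ vanishes on $(\Lambda',m')$. Let $J$ be a maximal union of consecutive cells on none of which $f$ vanishes identically. By Lemma~\ref{lem:spline} and the density condition, $J$ is bounded, say $J=[k,l]$. Since $f$ vanishes on the two adjacent cells, $k$ and $l$ are zeros of multiplicity $r-1$. By \eqref{eq:SW}, $f$ has at least
\[
(l-k-r+1)+2(r-1)=l-k+r-1
\]
zeros in $[k,l]$, contrary to Lemma~\ref{lem:spline}. By Proposition~\ref{prop:weak}, $(\Lambda,m)$ is a sampling set.

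For the converse let $B$ be the exponential B-spline, that is, the convolution of the functions $\delta_j^{-1}e^{-x/\delta_j}\chi_{[0,1]}(x)$, $j=1,\dots,r$. It is supported in $[0,r]$. Since $\cL B(s)=\prod_j(1-e^{-s-1/\delta_j})/E(s)$, it is a finite combination of integer translates of $g$.

Suppose that \eqref{eq:SW} fails for $\varepsilon$, $k$ and $l$. Then some nonzero combination $f$ of the $l-k-r+1$ functions $B(\cdot-i)$, $k\le i\le l-r$, has only zero samples in $[k+\varepsilon,l-\varepsilon]$. For $j\le r-2$, the function $f^{(j)}$ vanishes outside $(k,l)$ and has Lipschitz constant at most $C\|f\|_\infty$. This follows from Lemma~\ref{lem:coef}, because $g^{(r-1)}$ is bounded and decays exponentially. So all samples of $f$ are bounded by $C\varepsilon\|f\|_\infty$. For a sampling set this is impossible when $\varepsilon$ is small.
\end{proof}

\subsection{The critical density}
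We select a complete interpolating sequence by Chebyshev alternation. The use of alternating data to invert totally positive matrices goes back to \cite{BFP}, and the passage to finite sections to \cite{BJP}. In \cite{KW} alternation is used to choose nodes from the whole real line. Here they must be chosen from $\Lambda$.

\begin{proof}[Proof of Theorem~\ref{th:critical}]
The implication (c) $\Rightarrow$ (b) follows from Proposition~\ref{prop:baxter} with $A_{ik}=g(\lambda_i-k)$, and (b) $\Rightarrow$ (a) is clear.

Assume (a). By Proposition~\ref{prop:weak}, $\|c\|_\infty\le C_0\sup_\Lambda|f|$ for all $f\in V^\infty(g)$. Fix $R\in\N$ and consider the matrix $(g(\lambda-k))$ with $\lambda\in\Lambda$ and $|k|\le R$. Deleting the rows of $\ell^1$-norm less than $1/(2C_0)$ leaves a finite totally positive matrix $K$ with $\|c\|_\infty\le C_0\|Kc\|_\infty$.

Let $\tilde K$ be strictly totally positive and so close to $K$ that $\|c\|_\infty\le2C_0\|\tilde Kc\|_\infty$ for all $c$. Its first $2R$ columns form a Chebyshev system on the set of rows. Let $\tilde Kc$, with $c_R=1$, be the error of the best uniform approximation of the last column by the others. By Chebyshev's alternation theorem, $\tilde Kc$ attains its maximal modulus with alternating signs in $2R+1$ rows. Let $\tilde B$ be the square matrix formed by these rows, and let $e=((-1)^i)_i$. By (T3),
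\[
\|\tilde B^{-1}\|_{\infty\to\infty}=\|\tilde B^{-1}e\|_\infty=\frac{\|c\|_\infty}{\|\tilde Kc\|_\infty}\le2C_0.
\]
Now let $\tilde K\to K$ along a sequence for which the same rows are selected. We obtain points $\lambda^R_{-R}<\dots<\lambda^R_R$ of $\Lambda$ such that $B=(g(\lambda_i^R-k))_{|i|,|k|\le R}$ is invertible and $\|B^{-1}\|_{\infty\to\infty}\le2C_0$.

This bound is inherited by the sections of $B$. Indeed, let $X=B^{-1}$, and let $B'$ be obtained by deleting the last row and column. By (T2), $B'$ is invertible, and block inversion gives
\begin{equation}\label{eq:schur}
X_{ik}=(B'^{-1})_{ik}+\frac{X_{iR}X_{Rk}}{X_{RR}}.
\end{equation}
By (T3), both terms on the right have the sign $(-1)^{i+k}$. Hence $|(B'^{-1})_{ik}|\le|X_{ik}|$. The first row and column can be deleted in the same way. Therefore $\|B_I^{-1}\|_{\infty\to\infty}\le2C_0$ for every interval $I\subseteq[-R,R]$.

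For $I=\{i\}$ this says that $g(\lambda_i^R-i)\ge1/(2C_0)$. So $|\lambda_i^R-i|\le C$, uniformly in $i$ and $R$, and for each $i$ there are only finitely many possible values of $\lambda_i^R$. Along a diagonal subsequence of $R\to\infty$, each $\lambda_i^R$ is eventually equal to some $\lambda_i\in\Lambda$. The matrix $A=(g(\lambda_i-k))_{i,k\in\Z}$ satisfies $\|A_I^{-1}\|_{\infty\to\infty}\le2C_0$ for all $I$, and Proposition~\ref{prop:baxter} gives (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
Both the condition in the corollary and condition (c) imply that $\lambda_i-i$ is bounded, so we assume this. The two kernels are strictly totally positive. Hence the first part of \eqref{eq:det} follows from separation and compactness. Let $S(I)=\sum_{i\in I}(\lambda_i-i)$. It suffices to show that
\begin{equation}\label{eq:ratio}
\Delta_{\pm1}(I)/\Delta_0(I)\asymp\exp\big(\pm2aS(I)-a\,\#I\big).
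\end{equation}
For the Gaussian this holds with equality, because $g(\lambda-k\mp1)=g(\lambda-k)e^{\pm2a(\lambda-k)-a}$. For the hyperbolic secant, Cauchy's determinant formula shows that $\Delta_\nu(I)\prod_{i,j\in I}\cosh a(\lambda_i-j-\nu)$ is independent of $\nu$. For $I=[k,l]$ this gives
\[
\frac{\Delta_1(I)}{\Delta_0(I)}=\prod_{i\in I}\frac{\cosh a(\lambda_i-k)}{\cosh a(l+1-\lambda_i)}\asymp\prod_{i\in I}e^{a(2\lambda_i-k-l-1)},
\]
which is \eqref{eq:ratio}. The case of $\Delta_{-1}$ is symmetric.
\end{proof}

\section{Consequences for Gabor frames}\label{sec:gabor}

For windows $G=(g^1,\dots,g^N)$ and $b>0$ let
\[
\cG(G,\Lambda\times b\Z)=\big\{e^{2\pi ibkt}g^j(t-\lambda):\lambda\in\Lambda,\ k\in\Z,\ 1\le j\le N\big\}.
\]
We take $g^j=p_j(\frac d{dx})g$, where $p_1,\dots,p_N$ is a basis of the polynomials of degree less than $N$. The next theorem extends \cite[Theorem 6.2]{GRS20} to all totally positive functions.

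\begin{tm}\label{th:gabor}
Let $g$ be totally positive, let $G$ be as above, and let $\Lambda$ be separated.

(i) If $g$ has infinite type, then $\cG(G,\Lambda\times b\Z)$ is a frame for $L^2(\R)$ if and only if $D^-(\Lambda)>b/N$.

(ii) If $g$ has finite type $r\ge N+1$, then $\cG(G,\Lambda\times b\Z)$ is a frame if and only if $D^-(\Lambda)>b/N$ and, for some $\varepsilon>0$,
\begin{equation}\label{eq:SWx}
N\cdot\#\big(b\Lambda\cap[x+\varepsilon,x+l-\varepsilon]\big)\ge l-r+1\qquad\text{for all }x\in\R,\ l\in\N.
\end{equation}
\end{tm}

\begin{proof}
Dilations preserve total positivity and the type, so we may assume that $b=1$. The stated conditions are invariant under $\Lambda\mapsto-\Lambda$. The vector $G$ is the image of $(g,g',\dots,g^{(N-1)})$ under an invertible matrix. Hence, by \cite[Theorem 6.1]{GRS20}, $\cG(G,(-\Lambda)\times\Z)$ is a frame if and only if
\begin{equation}\label{eq:allx}
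(\Lambda+x,N)\text{ is a sampling set for }V^2(g)\text{ for every }x\in\R.
\end{equation}
Sufficiency now follows from Theorems~\ref{th:main} and~\ref{th:finite}.

Assume \eqref{eq:allx}. To get the strict density inequality we use a deformation argument, as in \cite{GOR}. We claim that $(a\Lambda,N)$ is a sampling set for some $a>1$. If not, there are $a_n\downarrow1$ and $f_n\in V^\infty(g)$ whose coefficients have supremum norm $1$ and whose samples on $(a_n\Lambda,N)$ tend uniformly to zero. Choose $k_n\in\Z$ at which the coefficient of $f_n$ has modulus at least $1/2$. Write $k_n/a_n=l_n-x_n$ with $l_n\in\Z$ and $x_n\in[0,1)$. Along a subsequence, $x_n\to x$, and the sets
\[
a_n\Lambda-k_n=a_n(\Lambda+x_n-l_n)\qquad\text{and}\qquad\Lambda+x-l_n
\]
converge to the same set $\Lambda'$. A subsequence of $f_n(\cdot+k_n)$ converges, locally uniformly with its first $N-1$ derivatives, to a nonzero element of $V^\infty(g)$ which vanishes on $(\Lambda',N)$. This contradicts \eqref{eq:allx} and Proposition~\ref{prop:weak}, and the claim is proved. By Proposition~\ref{prop:nec}, $N D^-(\Lambda)\ge a>1$.

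For finite type, Theorem~\ref{th:finite} now gives \eqref{eq:SW} for each $(\Lambda+x,N)$ with some $\varepsilon_x>0$. It then holds with $\varepsilon_x/2$ for all translates $\Lambda+x'$ with $|x'-x|<\varepsilon_x/2$. Compactness of $\R/\Z$ yields \eqref{eq:SWx}.
\end{proof}

For $N=1$ and $\Lambda=a\Z$ with $ab<1$, condition \eqref{eq:SWx} is automatic. Thus Theorem~\ref{th:gabor} contains the frame set theorem \cite[Theorem 1.1]{DGLST}.

\section{Postponed proofs}\label{sec:post}

\subsection{Proof of Proposition~\ref{prop:weak}}
By Lemma~\ref{lem:coef} and \eqref{eq:decay}, the sampling property means that the matrix with entries $g^{(j)}(\lambda-\gamma)$ is bounded below on $\ell^p(\Gamma)$. We index its rows by $(\lambda,j)\in\R^2$ and its columns by $(\gamma,0)\in\R^2$. A matrix indexed by separated subsets of a Euclidean space, with exponential off-diagonal decay, is bounded below on one $\ell^p$ if and only if it is bounded below on all of them. This is a special case of Sj\"ostrand's lemma in the form \cite[Proposition A.1]{GRS18}. Hence (a) $\Leftrightarrow$ (b).

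Suppose that sampling fails for $p=\infty$. Then there are functions $f_n$ whose samples tend uniformly to zero and whose coefficients satisfy $\|c^n\|_\infty=1$ and $|c^n_{\gamma_n}|\ge1/2$ for some $\gamma_n\in\Gamma$. After passing to a subsequence, the translates by $-\gamma_n$ have a weak limit $(\Lambda',m',\Gamma')$ and the translated coefficients converge. By \eqref{eq:decay}, $f_n(\cdot+\gamma_n)$ converges locally uniformly, with the relevant derivatives, to some $f\in V^\infty(g,\Gamma')$. This function vanishes on $(\Lambda',m')$, and it is nonzero by Lemma~\ref{lem:coef}. Hence (c) $\Rightarrow$ (a).

Finally, assume (b), and let $f\in V^\infty(g,\Gamma')$ vanish on $(\Lambda',m')$. By \eqref{eq:decay}, the lower sampling inequality for $p=\infty$ passes to the weak limit for finitely supported coefficient sequences. We apply it to $(\chi(\gamma)c_\gamma)$, where $\chi(x)=\max(1-\varepsilon|x|,0)$. The corresponding samples are
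\[
\sum_{\gamma\in\Gamma'}\big(\chi(\gamma)-\chi(\lambda)\big)c_\gamma g^{(j)}(\lambda-\gamma)=O(\varepsilon),
\]
uniformly in $\lambda\in\Lambda'$. Letting $\varepsilon\to0$ gives $c=0$, which is (c). \qed

\subsection{Proof of Proposition~\ref{prop:baxter}}
We show that both conditions are equivalent to the existence of $C,\tau>0$ such that all $A_I$ are invertible and
\begin{equation}\label{eq:invdecay}
|(A_I^{-1})_{ik}|\le Ce^{-\tau|i-k|}\qquad\text{for all }I\text{ and }i,k\in I.
\end{equation}
This estimate bounds $A_I^{-1}$ uniformly on $\ell^\infty$ and on $\ell^2$. In particular, $A$ and $A^T$ are then bounded below on $\ell^2(\Z)$, so $A$ is invertible.

Suppose that $\sup_I\|A_I^{-1}\|_{\infty\to\infty}<\infty$. The matrices $(e^{\pm\tau(i-k)}A_{ik})_{i,k\in I}$ differ from $A_I$ by $O(\tau)$ in norm, uniformly in $I$. For small $\tau$ their inverses are therefore uniformly bounded. These inverses have the entries $e^{\pm\tau(i-k)}(A_I^{-1})_{ik}$, and \eqref{eq:invdecay} follows.

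For $I=[a,b]$ we write $I'=[a,b-1]$, $I''=[a+1,b]$ and $I^\circ=[a+1,b-1]$. We put $\Delta_0(\emptyset)=1$ and
\[
\rho_\pm(I)=\frac{\Delta_{\pm1}(I)}{\Delta_0(I)},\qquad p(I)=\frac{\Delta_0(I)}{\Delta_0(I')}.
\]
Assume \eqref{eq:invdecay}. Then $1/p(I)=(A_I^{-1})_{bb}\le C$, and so $\Delta_0(I)\ge C^{-\#I}$. By Cramer's rule,
\[
\rho_+(I)=\Big|\sum_{i\in I}(A_I^{-1})_{ai}A_{i,b+1}\Big|\le Cq^{\#I}
\]
for some $q<1$, and similarly for $\rho_-(I)$. This proves \eqref{eq:det}.

Conversely, assume \eqref{eq:det}. For $\#I\ge2$ the Desnanot--Jacobi identity reads
\[
\Delta_0(I)\Delta_0(I^\circ)=\Delta_0(I')\Delta_0(I'')-\Delta_1(I')\Delta_{-1}(I''),
\]
that is, $p(I)=p(I'')\big(1-\rho_+(I')\rho_-(I'')\big)$. The last factor lies in $(0,1]$ and is at least $1-Cq^{2\#I}$. For intervals of bounded length, $p(I)$ is bounded below by the first part of \eqref{eq:det}. It follows that $p(I)\asymp1$ for all $I$. Symmetrically $\Delta_0(I)\asymp\Delta_0(I'')$, and hence $\Delta_0(I')\asymp\Delta_0(I'')$. Transposition exchanges $\Delta_1(I')$ and $\Delta_{-1}(I'')$, so $A^T$ satisfies \eqref{eq:det} as well.

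Let $u^I$ and $v^I$ be the vectors supported in $I$ that are determined by
\[
u^I_b=1,\quad Au^I=0\text{ on }I',\qquad\qquad v^I_a=1,\quad Av^I=0\text{ on }I''.
\]
The difference $u^I-u^{I''}$ is supported in $I'$ and is annihilated by the rows in $I^\circ$. It therefore equals $u^I_a\,v^{I'}$, and $|u^I_a|=\rho_+(I')$ by Cramer's rule. With the symmetric argument we obtain the Levinson recursion
\[
u^I=u^{I''}\pm\rho_+(I')\,v^{I'},\qquad v^I=v^{I'}\pm\rho_-(I'')\,u^{I''}.
\]
Choose $\tau>0$ with $qe^\tau<1$. Let $U_n$ be the least constant such that $|u^I_k|\le U_ne^{-\tau(b-k)}$ and $|v^I_k|\le U_ne^{-\tau(k-a)}$ whenever $\#I=n$. Then $U_1=1$, and the recursion gives
\[
U_{n+1}\le U_n\big(1+C(qe^\tau)^n\big).
\]
Hence $\sup_nU_n<\infty$. The same bounds hold for the vectors $\tilde u^I$ associated with $A^T$.

The last column of $A_I^{-1}$ is $u^I/p(I)$, and its last row is $\tilde u^I/p(I)$. Repeated use of the block inversion formula \eqref{eq:schur} therefore gives
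\[
(A_I^{-1})_{ik}=\sum_{j=\max(i,k)}^{b}\frac{u_i^{[a,j]}\,\tilde u_k^{[a,j]}}{p([a,j])}.
\]
The $j$-th term is bounded by $Ce^{-\tau(j-i)-\tau(j-k)}$, and \eqref{eq:invdecay} follows. \qed

\end{document}
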